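\documentclass{article}

\usepackage{a4wide,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbf S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\grad}{grad}

\title{On the conjugacy problem in Artin--Tits groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Garside theory solves the conjugacy problem in braid groups and in the other Artin--Tits groups of spherical type. Beyond these, the problem has been solved only for special families. We prove that it is solvable in every finitely generated Artin--Tits group.

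The role of the ultra summit set is played by the axis of an isometry. We show that if an irreducible Artin--Tits group is neither spherical nor affine, then its Artin complex has an invariant CAT($-1$) metric, in which axes are unique and can be computed. In affine type, where flats cannot be avoided, we use a complex hyperbolic deformation of the complement of the mirrors. Both arguments rest on a monotonicity property of the flat metrics defined by Dunkl connections.
\end{abstract}

\section{Introduction}

Let $S$ be a finite set, and choose $m_{st}=m_{ts}\in\{2,3,\ldots,\infty\}$ for all distinct $s,t\in S$. The corresponding {\bf Artin--Tits group} is
$$
G=\langle\, S\mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \mbox{ if } m_{st}<\infty\,\rangle .
$$
Adding the relations $s^2=1$ gives a Coxeter group $W$. One says that $G$ is {\bf spherical} if $W$ is finite, and {\bf affine} if $W$ is an irreducible Euclidean reflection group.

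The conjugacy problem was solved in braid groups by Garside~\cite{Garside}, and in all spherical groups by Brieskorn--Saito~\cite{BS} and Deligne~\cite{Deligne}. Later versions of this solution use cycling to reach a finite invariant of the conjugacy class, the ultra summit set~\cite{Gebhardt,BGG}. Gonz\'alez-Meneses and Gebhardt~\cite{GG} proved that cycling is surjective in spherical type, and that rigid braids of canonical length greater than one have opposite left and right ultra summit graphs. All this depends on the Garside element, which the positive monoid has only in spherical type.

Other methods have solved the conjugacy problem for several families, among them the groups of large type~\cite{AS,Appel}, the two-dimensional groups~\cite{HO1} and the groups of type FC~\cite{HO2}. In affine type the word problem was solved in~\cite{MS}. We refer to~\cite{Boyd} for a survey. Proofs of the $K(\pi,1)$ conjecture and of the parabolic intersection conjecture have recently been announced~\cite{OAI1,OAI2}. We do not use them. As far as we know, the conjugacy problem has remained open in general. Our main result settles it.

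\begin{theorem}\label{T:main}
The conjugacy decision problem and the conjugacy search problem are solvable in every finitely generated Artin--Tits group.
\end{theorem}

Cycling a rigid braid amounts to moving along a periodic path on which the braid acts by translation. We look for such a path in the {\bf Artin complex} $\Sigma$, whose simplices are the cosets of the proper standard parabolic subgroups. It is canonical as soon as $\Sigma$ is negatively curved, and this turns out to be the usual situation.

\begin{theorem}\label{T:hyperbolic}
If $G$ is irreducible, and neither spherical nor affine, then $\Sigma$ has a $G$-invariant piecewise hyperbolic CAT($-1$) metric.
\end{theorem}

We prove this by deforming the shape of the simplices, using induction on $S$. The induction needs a starting point in each spherical type, which is provided by the next statement.

\begin{theorem}\label{T:cover}
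Let $M$ be the complement of the complexified mirrors of a finite Coxeter group, with its Euclidean metric. The metric completion of the universal cover of $M$ is CAT($0$).
\end{theorem}

This was conjectured by Allcock~\cite{Allcock}, see also~\cite{PP}. It implies the conjecture of Charney and Davis~\cite{CD} that the Artin complex of a spherical group is CAT($1$), which was proved in types $A_3$ and $B_3$ in~\cite{Charney4,GH}. We know of no published proof, and our algorithm depends on the details of the argument, so we give it in full.

The argument uses the flat K\"ahler metrics of Couwenberg, Heckman and Looijenga~\cite{CHL}, whose completions were described by de Borbon and Panov~\cite{dBP,dBP2}. We show that their unit spheres shrink monotonically as the parameter grows. A short closed geodesic would survive the shrinking, and we show that it cannot survive to the end. The inequality behind the monotonicity was suggested by Hamilton's Harnack estimate~\cite{Hamilton}, and cone angles less than $\pi$ play the same role in it as in~\cite{Weiss}. The stability of short closed geodesics is an idea of Bowditch~\cite{Bowditch}.

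\begin{remark}
We prove that an algorithm exists for each group. It uses finitely many constants depending on the group, which we do not compute. We obtain no useful bound on its running time.
\end{remark}

Section~\ref{S:basic} collects background material. Theorem~\ref{T:cover} is proved in Section~\ref{S:cover}, and Theorem~\ref{T:hyperbolic} in Section~\ref{S:complex}. In Section~\ref{S:effective} we show that geodesics can be computed, although the spaces involved are not locally compact. Theorem~\ref{T:main} is proved in Section~\ref{S:conjugacy}.

\section{Background on groups and complexes}\label{S:basic}

\subsection{Artin--Tits groups}

We write $|g|$ for the word length of $g\in G$, and $\bar g$ for its image in $W$. A subset $T\subset S$ generates subgroups $W_T$ and $G_T$, and $G_T$ is the Artin--Tits group on $T$~\cite{vdL}. A coset $gG_T$ will be called a {\bf cell}.

\begin{theorem}\label{T:retraction}{\rm\cite{CP,BP}}
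There is a map $\pi_T:G\to G_T$ with $\pi_T(1)=1$ and the following property. Let $g\in G$ and $s\in S$, and let $v$ be the shortest element of $W_T\bar g$. Then $\pi_T(gs)=\pi_T(g)t$ if $vsv^{-1}=t\in T$, and $\pi_T(gs)=\pi_T(g)$ otherwise.
\end{theorem}

It follows that $\pi_T$ is $1$-Lipschitz, can be computed on words, and satisfies $\pi_T(pg)=p\,\pi_T(g)$ for $p\in G_T$. So a solution to the word problem also decides membership in $G_T$. For a cell $c=hG_T$ we define the {\bf projection} $\pi_c(g)=h\,\pi_T(h^{-1}g)$. These projections are equivariant under $G$ and under automorphisms of the Coxeter graph.

We shall use three more known facts.
\begin{enumerate}
\item If $v$ is shortest in $W_Tv$ and $vTv^{-1}=T$, then $v$ centralizes every non-spherical component of $T$. Indeed, $v$ is a product of Deodhar's elementary conjugations~\cite{Deodhar}, each of which moves only spherical components.
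\item In spherical type, the normal form $a^{-1}b$, with $a,b$ positive, coprime and in Garside normal form, is biautomatic~\cite{Charney}. It is invariant under graph automorphisms, and the normal form of an element of $G_T$ involves only $G_T$.
\item In spherical type, $G_T\cap vG_Uv^{-1}=hG_{U'}h^{-1}$ for some $h\in G_T$ and $U'\subset T$~\cite{CGGW,BP}.
\end{enumerate}

Let $K$ be the simplex of rays in $\R_{\geq0}^S$. The Artin complex is $\Sigma=\Sigma_S=(G\times K)/\!\sim$, where $(g,x)\sim(h,x)$ if $g^{-1}h\in G_{\{s\,:\,x_s=0\}}$. Its simplices correspond to the cells $gG_T$ with $T\neq S$, and we identify its {\bf chambers} $gK$ with the elements of $G$. It is simply connected if $|S|\geq3$, because each relation involves only two generators.

Let $N$ be the symmetric matrix with $N_{ss}=0$ and $N_{st}=2\cos(\pi/m_{st})$. Let $\rho_T$ be the largest eigenvalue of its principal submatrix on $T$. Suppose that $S$ is irreducible. Then $\rho_T<\rho_S$ for $T\neq S$. Moreover, $G$ is spherical if and only if $\rho_S<2$, and affine if and only if $\rho_S=2$.

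We write $\Sigma_S(\lambda)$ for the Artin complex in which $K$ is the simplex of constant curvature whose inward normals have Gram matrix $\lambda I-N$. It is a spherical simplex if $\lambda>\rho_S$. For irreducible $S$ it is a Euclidean simplex if $\lambda=\rho_S$, and a compact hyperbolic simplex if $\lambda$ is slightly smaller. In all cases the link of $gG_T$ is $\Sigma_T(\lambda)$. If $T$ is reducible, this link is the spherical join of the complexes of its components.

\subsection{Short circles}

All polyhedral complexes below have finitely many shapes of cells. We use the following facts from~\cite[Chapters I.7, II.4 and II.5]{BH}. Such a complex is complete and, if connected, geodesic. A geodesic of bounded length consists of boundedly many segments, each contained in a cell. The curvature is locally at most that of the cells if and only if all links are CAT($1$), which is called the {\bf link condition}. For a simply connected Euclidean or hyperbolic complex the bound is then global, and every cellular isometry has a fixed point or an axis~\cite{Bridson}.

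Let $Z$ be a connected spherical complex satisfying the link condition. We write $\sys(Z)$ for the minimum of $2\pi$ and twice the injectivity radius. Triangles of perimeter less than $\sys(Z)$ satisfy the CAT($1$) inequality. If $\sys(Z)<2\pi$, then $Z$ contains an isometrically embedded circle of length $\sys(Z)>0$.

\begin{lemma}\label{L:systole}
For each $\ell_0<2\pi$ there is $\eps>0$ with the following property. Let $d$ and $d'$ be $(1+\eps)$-bi-Lipschitz piecewise spherical metrics on $Z$ that satisfy the link condition, with $\ell=\sys(d)\leq\ell_0$. Let $f:(Z,d)\to(Z,d')$ be $k$-Lipschitz, where $k\leq1+\eps$, and suppose that $f$ moves points by at most $\eps\ell$. Then $\sys(d')\leq k\ell$.
\end{lemma}

\begin{proof}
Suppose not. Take four equally spaced points $p_1,\ldots,p_4$ on an isometric circle of length $\ell$. Their images $q_i$ form a quadrilateral with sides at most $k\ell/4$, and $d'$-balls of this radius are convex. Move $q_2$ and $q_4$ to the midpoint of $q_1q_3$, and then move $q_1$ and $q_3$ there. In this way we deform $(p_i)$ to a constant quadruple, through quadruples whose sides have $d$-length at most $(\frac14+2\eps)\ell$.

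Stop the deformation when the shorter diagonal first has length $(\frac12-5\eps)\ell$. The two triangles on this diagonal have perimeter less than $\ell$. By comparison, their remaining vertices are within $O(\sqrt\eps)\ell$ of its midpoint, uniformly for $\ell\leq\ell_0$. For small $\eps$ the other diagonal is then shorter, a contradiction.
\end{proof}

\begin{corollary}\label{C:systole}
Let $d_t$ be a family of such metrics, continuous in the bi-Lipschitz sense. Suppose that there are maps $(Z,d_t)\to(Z,d_{t+\eps})$ which tend uniformly to the identity as $\eps\downarrow0$, with Lipschitz constant $1-\gamma(t)\eps+o(\eps)$, where $\gamma\geq0$ is continuous. If $\sys(d_{t_0})<2\pi$, then $\sys(d_t)\leq\sys(d_{t_0})\exp(-\int_{t_0}^t\gamma)$ for $t\geq t_0$.
\end{corollary}

\begin{proof}
Lemma~\ref{L:systole}, applied to the identity in both directions, shows that $\sys(d_t)$ is continuous. Applied to the given maps, it bounds the upper right derivative of $\log\sys(d_t)$ by $-\gamma(t)$ wherever $\sys(d_t)<2\pi$.
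\end{proof}

In a CAT($0$) space, the sum of the squares of the diagonals of a quadrilateral is at most the sum of the squares of its sides. Four equally spaced points on an isometric circle violate this {\bf quadrilateral inequality} by a factor of $2$.

\section{Covers of mirror complements are CAT(0)}\label{S:cover}

\subsection{Dunkl metrics}\label{SS:dunkl}

Let $W$ be a finite reflection group acting on a complexified Euclidean space $V=V_0\oplus\cdots\oplus V_k$. Here $V_0$ is fixed, and the other summands belong to the irreducible factors of $W$. For a mirror $H=\ker\alpha_H$, let $\pi_H$ be the orthogonal projection onto $H^\perp$. Put $\delta=\prod\alpha_H$, $M=\{\delta\neq0\}$ and
$$
A(v,w)=\sum_H\frac{\alpha_H(v)}{\alpha_H(z)}\,\pi_Hw,\qquad \nabla^\kappa=d-\kappa A .
$$
The {\bf Dunkl connection} $\nabla=\nabla^\kappa$ is flat, torsion free and $W$-invariant~\cite[\S2]{CHL}. The operator $\sum\pi_H$ acts on $V_i$ as a scalar $c_i$, which is half the Coxeter number. We call $\kappa$ {\bf admissible} if $0\leq\kappa<1/c_i$ for all $i\geq 1$. The polar part of $A$ along $H$ is determined by the reflection in $H$. Hence an equivariant change of coordinates alters $A$ and $\nabla$ only by holomorphic tensors.

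The next lemma is a version with parameters of the local product decomposition of~\cite{CHL,dBP}.

\begin{lemma}\label{L:chart}
Let $\nabla'_\kappa$ be flat, torsion free, $W$-invariant connections near $0$, for $\kappa$ near an admissible value. Suppose that $\nabla'_\kappa-\nabla^\kappa$ is holomorphic in $(z,\kappa)$. Then $\nabla'_\kappa$ is carried to $\nabla^\kappa$ by an equivariant biholomorphic germ $\Psi_\kappa$, tangent to the identity and holomorphic in $\kappa$.
\end{lemma}

\begin{proof}
The eigenvalues of $P=\kappa\sum\pi_H$ do not differ by nonzero integers. By Takano's theorem~\cite{Takano} there is a unique holomorphic gauge transformation $\Gamma$ with $\Gamma(0)=\Id$ and $\nabla'\Gamma=\Gamma\nabla$. It solves a non-resonant Fuchsian equation along each ray, so it is holomorphic in $\kappa$.

Since $\nabla'$ is torsion free, the $V$-valued $1$-form $\Gamma^{-1}$ is $\nabla$-closed. Write it as $\sum_{m\geq1}\omega_m$, where $\omega_m$ has coefficients of degree $m-1$, and let $E$ be the linear Euler field. Then $\zeta=\sum(m-P)^{-1}\omega_m(E)$ satisfies $\nabla\zeta=\Gamma^{-1}$. The invariant field $\Gamma(1-P)\zeta$ has parallel $\nabla'$-derivative, so it preserves $\nabla'$. Its linear part is the identity. Let $\Psi_\kappa$ be its Poincar\'e linearization. In the new coordinates $\nabla'-\nabla$ is holomorphic and homogeneous of degree $-1$, so it vanishes.
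\end{proof}

Suppose now that $W$ is irreducible and $V_0=0$. Write $n=\dim V$, $c=c_1$ and $a=1-c\kappa$. Then $A(E,v)=cv$ and $\nabla E=a\Id$. If $n=1$ we use the flat metric $h=|z|^{-2\kappa}|dz|^2$. Let $n\geq2$ and $0\leq\kappa\leq1/c$. Such a $\kappa$ is admissible for the stabilizer $W_x$ of any $x\neq0$, so Lemma~\ref{L:chart} applies at $x$. We call the result a {\bf chart} at $x$.

We recall how to construct a parallel Hermitian form; compare~\cite[\S3]{CHL}. Let $s$ be a wall of the real fundamental chamber. A chart at a generic point of $s$ provides a real parallel vector $n_s=z^\kappa\partial_z$ and covector $\phi_s=z^{-\kappa}dz$ over the chamber, where $z$ is the normal coordinate. The generator $s$ of $G=\pi_1(M/W)$ has monodromy $1-(1+q)\,n_s\otimes\phi_s$, with $q=e^{\pm i\pi\kappa}$. The braid relations and continuity from $\kappa=0$ give
$$
\phi_s(n_t)\,\phi_t(n_s)=\frac{\cos^2(\pi/m_{st})}{\cos^2(\pi\kappa/2)},
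$$
and both factors vanish if $m_{st}=2$. As the Coxeter graph is a tree, we can rescale so that
\begin{equation}\label{E:gram}
\bigl(\phi_s(n_t)\bigr)=I-\frac{N}{2\cos(\pi\kappa/2)} .
\end{equation}

Since $\rho_S=2\cos(\pi/2c)$, this matrix is positive definite for $a>0$, and its least eigenvalue has a simple zero at $a=0$. The $n_s$ form a basis even when $a=0$. Otherwise a parallel covector killing all of them would extend to a nonzero holomorphic $1$-form on $V$ invariant under dilations, which is impossible. Let $h=h_\kappa$ be the form with Gram matrix~\eqref{E:gram} in this basis, linear in its first argument. It is parallel, $W$-invariant and analytic in $\kappa$. At $a=0$ its kernel is spanned by $E$. The function $\psi=h(E,E)/a$ is analytic in $\kappa$, and at $a=0$ it is a positive constant, which we normalize to be $1$.

For $a>0$ the field $e=E/a$ is the position vector in flat coordinates, and $h$ is a cone metric with radius $r=|e|$. For a general $W$ and admissible $\kappa$, the {\bf model metric} is the product of the Euclidean metric on $V_0$ and these metrics on the $V_i$. In a chart, with coordinates $(\tau,z_1,\ldots,z_k)$, invariance under the local monodromy forces
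\begin{equation}\label{E:split}
h=b\oplus h_1\oplus\cdots\oplus h_k .
\end{equation}
Here $b$ is a constant form on $V_0$, and $h_i$ is a multiple of the model metric on $V_i$. We write $e_i$ and $r_i$ for the position vector and the radius of $h_i$.

For $a>0$ the completion of $(M,h)$ is $V$, and it is a polyhedral cone~\cite[Theorem 1.1]{dBP}. Let $X_\kappa$ be the completion of the universal cover $\widetilde M$. It is the cone over a spherical complex $\Sph_\kappa$. For $a=0$ the form $h$ defines a flat metric on $\mathbb P(M)$, whose completion is again polyhedral (see~\cite{dBP2}, or apply~\cite{LP} to~\eqref{E:split}). Let $Y$ be the completion of its universal cover.

Forgetting the mirrors that miss $x$ shows that the local fundamental group at $x$ injects into $\pi_1(M)$. It also injects into $\pi_1(\mathbb P(M))$, because $\mathbb P(M)$ is the slice $\{\alpha_H=1\}$ of $M$ for any $H\not\ni x$. So $Y$, and $X_\kappa$ away from its apex, are locally products of a Euclidean space and of cones $X_\kappa$ of smaller rank. Moreover $Y$ is simply connected, since loops can be pushed off its singular set.

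Let $d_j$ denote the distance to the union of the intersections of mirrors of complex codimension $j$. From now on ``locally'' refers to neighbourhoods in $V$, and estimates are locally uniform in $\kappa$.

\begin{lemma}\label{L:estimates}
For any $W$ and admissible $\kappa$, the following hold in the model metric.
\begin{enumerate}
\item A $W$-invariant holomorphic tensor with at most one vector index is locally bounded by a constant times its Euclidean supremum.
\item $|A|\leq C/d_1$.
\item If $\zeta$ is an invariant vector field on $M$, and $\zeta$ and $\nabla\zeta$ are locally bounded, then $\zeta\log|\delta|$ is locally bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the rank. Invariant holomorphic tensors are generated, over the invariant functions, by finitely many products of homogeneous polynomial tensors on the factors. In (3) we may treat one factor at a time, keeping the other variables fixed. So let $W$ be irreducible. Charts give all three statements away from $0$, and it remains to rescale.

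Consider a tensor with coefficients of degree $m$, with $j$ covector indices and $l\leq1$ vector indices. Its norm is homogeneous of degree $m+(j-l)(1-a)$ in $z$. This degree is nonnegative, because an invariant vector field has $m\geq1$. This gives (1). Both sides of (2) have the same homogeneity.

In (3), the value of $\zeta$ at radius $r$ is within $O(r)$ of its images under the generators of the monodromy. There is no invariant vector, so $|\zeta|=O(r)$. The rescalings of $\zeta$ therefore satisfy uniform bounds on the unit annulus, where the induction hypothesis applies.
\end{proof}

If $\theta$ is an invariant holomorphic vector field, then $\pi_H\theta$ vanishes on $H$, so $\nabla\theta$ is holomorphic. In the same way $[\pi_H,\nabla\theta]$ vanishes on $H$, so $\nabla^2\theta$ is holomorphic. Thus (1) applies to all three tensors.

\subsection{The main inequality}

\begin{proposition}\label{P:inequality}
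If $W$ is irreducible and $\kappa$ is admissible, then $|h(A(v,v),E)|\leq c\,h(v,v)$ for every tangent vector $v$ of $M$.
\end{proposition}

\begin{proof}
The case $n=1$ is immediate, and $\kappa=0$ follows by continuity. So let $n\geq2$ and $\kappa>0$. Write $\square=\sum\partial_j\bar\partial_j$ in unitary flat coordinates. We shall smooth $A$ with the resolvent of $\square$, and show that the positivity of the current $\bar\partial A$ is preserved.

\smallskip
{\it Step 1: barriers.} The cone $V$ has cone angles less than $2\pi$, so it is an Alexandrov space of nonnegative curvature. By~\cite{KMS,Sturm} it has two-sided Gaussian heat kernel bounds, and nonnegative subharmonic functions on it satisfy the mean value inequality. Hence the kernel $k(x,y)$ of $(1-\square)^{-1}$ is comparable to $d(x,y)^{2-2n}$ for $d(x,y)\leq1$, and decays exponentially. In a ball of radius $R$, the set $\{d_j\leq\eps\}$ has volume $O(\eps^{2j}R^{2n-2j})$. So $\int k(x,y)|A(y)|\,dy$ is bounded, by Lemma~\ref{L:estimates}. Put
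$$
w_1=-\log|\delta|^2+r^2+C,\qquad w_2(x)=\int k(x,y)\,d_2(y)^{-7/2}\,dy .
$$
For large $C$, both functions are positive and finite on $M$ and satisfy $(1-\square)w_j\geq0$. The first tends to infinity at the mirrors and at infinity. The second is at least a constant times $d_2^{-3/2}$ where $d_2\leq1$.

Solving Dirichlet problems on an exhaustion of $M$ gives a tensor $B$ on $M$ with $(1-\square)B=A$ and $|B|\leq\int k|A|$. The barrier $w_1$ shows that it is the only bounded solution, so it is $W$-invariant. Define
$$
R(v_1,v_2;v_3,v_4)=h\bigl((\bar\partial_{v_3}B)(v_1,v_2),v_4\bigr).
$$
Since $A$ is holomorphic, $\square R=R$ on $M$. Interior estimates give $|R|\leq C(1+1/d_1)$. Let $\mathcal C$ be the closed convex cone generated by the tensors $l(v_1)\,l(v_2)\,\overline{l(v_3)}\,\overline{l(v_4)}$, where $l$ is a complex linear form. It is invariant under parallel transport. We claim that $R\in\mathcal C$.

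\smallskip
{\it Step 2: the function $f=\operatorname{dist}(R,\mathcal C)$ is bounded near a generic point of a mirror.} Take unitary flat coordinates $(\tau,y)$ there, with $y$ a multiple of $z^{1-\kappa}$. Up to a positive constant, the polar part of $A$ is $y^{-1}dy^2\otimes\partial_y$. The remainder $A'$ is bounded together with all its $\tau$-derivatives, by Lemma~\ref{L:estimates}. For the polar part there is the explicit bounded solution
$$
y^{-1}\bigl(1-2|y|K_1(2|y|)\bigr)\,dy^2\otimes\partial_y ,
$$
where $K_j$ denotes the modified Bessel function. Its coefficient has $\bar\partial_y$-derivative $2K_0(2|y|)>0$, so its contribution to $R$ lies in $\mathcal C$. Subtracting it from $B$ leaves a bounded $B'$ with $(1-\square)B'=A'$. We must bound $\bar\partial B'$.

All $\tau$-derivatives of $B'$ are bounded, by Bernstein's method. Namely, mollify in $\tau$ and apply the maximum principle to $\chi^2|\nabla_\tau B'|^2+C|B'|^2$, where $\chi$ is a cutoff function, and then repeat. The barrier $-\log|y|$ allows us to ignore the mirror. Hence every component $\beta$ of $B'$ is bounded and has bounded $\partial_y\bar\partial_y\beta$.

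Fix $\tau$ and write $y=\varrho e^{i\varphi}$. Let $j\in\{-1,0,1,2\}$ be the number of factors $dy$ minus the number of factors $\partial_y$ in the component $\beta$. The reflection rotates $y$ through $\pi(1-\kappa)$. So invariance gives
$$
\beta=\sum_\nu\beta_\nu(\varrho)e^{i\nu\varphi},\qquad \nu\in-j+\tfrac{2}{1-\kappa}\,\Z .
$$
The essential point is that {\it no such $\nu$ lies in $(-1,0)$}. The modes $\sigma_\nu=\beta_\nu'-\nu\beta_\nu/\varrho$ of $2\bar\partial_y\beta$ satisfy
$$
\sigma_\nu'+(\nu+1)\sigma_\nu/\varrho=F_\nu ,
$$
where the $F_\nu$ are the modes of a bounded function. If $\nu\geq0$, the homogeneous solution $\varrho^{-\nu-1}$ would make $\beta_\nu$ unbounded, so we may integrate from $0$. If $\nu\leq-1$, we integrate from a fixed radius $\varrho_0$. In both cases $|\sigma_\nu(\varrho)|\leq|\sigma_\nu(\varrho_0)|+\int_0^{\varrho_0}|F_\nu|$. By Minkowski's inequality the mean squares of $\bar\partial_y\beta$ on circles are bounded. Interior estimates on discs of radius comparable to $|y|$ then bound $\bar\partial_y\beta$ itself.

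\smallskip
{\it Step 3: $f=0$.} The function $f$ is a supremum of parallel linear functionals of $R$, so $\square f\geq f$ on $M$. The mirrors are polar sets, so by Step 2 the function $f$ is subharmonic on $\{d_2>0\}$. The mean value inequality on balls of radius $\frac12\min(1,d_2)$ improves the bound $f\leq C(1+1/d_1)$ to $f\leq C(1+1/d_2)$. Hence $f-\eps(w_1+w_2)$ attains its maximum in $M$, and this maximum cannot be positive. Letting $\eps\to0$ proves the claim.

\smallskip
{\it Step 4: scaling.} Let $B_t$ be the bounded solution of $(1-t\square)B_t=A$, and define $R_t$ from it as above. In flat coordinates $A$ is homogeneous of degree $-1$. So uniqueness gives $B_t(\mu w)=\mu^{-1}B_{t/|\mu|^2}(w)$ for complex $\mu$. It follows that $R_t\in\mathcal C$ and $|B_t|\leq Ct^{-1/2}$. Differentiating with respect to $\bar\mu$ gives $\bar\partial_eB_t=-t\,\partial_tB_t$.

The difference $B_t-A$ solves $t\square F=F$, and it is $O(t^{-1/2})$ on a fixed ball in $M$. So it tends to $0$ at the centre of the ball as $t\to0$. Therefore $A=\int_0^\infty\bar\partial_eB_t\,dt/t$. Every element of $\mathcal C$ satisfies $|R(v,v;e,e)|\leq R(e,v;e,v)$. Integrating, we get
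$$
|h(A(v,v),e)|\leq h(A(e,v),v)=\frac ca\,h(v,v). \qedhere
$$
\end{proof}

\subsection{The spheres shrink}

Let $W$ be irreducible with $n\geq 2$, and let $0\leq\kappa\leq1/c$. A dot denotes the derivative in $\kappa$. Put
$$
u=\frac{\log\psi}{a},\qquad \eta=\partial u=\frac{h(\cdot,E)}{a\psi},\qquad \vartheta=\im\eta,\qquad g=\partial\bar\partial u=\frac h\psi-a|\eta|^2 .
$$
These are analytic in $\kappa$ up to $a=0$, and $u(\mu z)=u(z)+\log|\mu|^2$. The form $g$ is a K\"ahler metric on $\mathbb P(M)$, and at $a=0$ it is the metric of $Y$. For $a>0$ we have $r^2=\psi/a$, and the metric of the unit sphere $M/\R_+$ is
\begin{equation}\label{E:sphere}
a\,g+a^2\vartheta^2 .
\end{equation}

Vectors in $\ker\eta$ will be called {\bf horizontal}. We say that a vector field $\zeta$ on $M$ is {\bf moderate} if, locally, it is bounded in the model metric of a chart and satisfies $|\zeta\log|\delta||\leq C(1+|\log|\delta||)$. By Gronwall's lemma, its trajectories do not reach the mirrors in finite time. Following Moser's method, we define a horizontal field $\xi$ by $g(v,\xi)=-\frac12\partial\dot u(v)$.

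\begin{proposition}\label{P:flow}
The field $\xi$ is moderate on $V\setminus\{0\}$, uniformly for $0\leq\kappa\leq1/c$. Its flow is an isotopy of $M$ that commutes with $W$ and $\C^*$. After pulling back by this isotopy, $\vartheta$ is independent of $\kappa$, and $|\dot g|\leq\min(C,c/a)\,g$.
\end{proposition}

\begin{proof}
In a chart at $x\neq0$ we have $E=x+a(\tau+\sum e_i)$, since the difference of the two sides is parallel and vanishes at $x$. Write $b(\tau,x)=a\,l(\tau)$. Then $l(x)=1$ at $a=0$, and
$$
u=U(\kappa,s)=\frac{\log(l(x)+as)}{a},\qquad s=2\re l(\tau)+b(\tau,\tau)+\sum r_i^2 ,
$$
where $U$ is analytic. The form $g+|\eta|^2$ is uniformly comparable to the model metric near $x$. Let $\theta$ be the velocity of $\Psi_\kappa$, which is an invariant holomorphic field. Then
$$
\dot u=U_\kappa+U_s\cdot\bigl(\dot s+2\re\partial s(\theta)\bigr).
$$
The gradient of $\re\partial s(\theta)$ is invariant and bounded, with bounded derivative. So it is moderate by Lemma~\ref{L:estimates}. Next, $r_i^2$ is a multiple of $\exp(a_iu_i)$, where the subscript refers to the factor $V_i$. Hence the gradient of $\partial_\kappa r_i^2$ is a multiple of $\xi_i$ plus $O(1+|\log r_i|)\,e_i$, where $\xi_i=0$ in rank one. This is moderate by induction and homogeneity. Thus $\partial\dot u$ is bounded, and so is $\xi$. Finally $h(v,\xi)=-\frac\psi2\partial\dot u(v)$. So the $V_i$-components of $\xi$ are bounded combinations of $e_i$ and the fields just considered, and $\xi$ is moderate.

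We have $d\vartheta=i\partial\bar\partial u$, so $L_\xi\vartheta=-\im\partial\dot u=-\dot\vartheta$. For $a>0$, the metric $g$ is a multiple of the Fubini--Study metric in flat coordinates, and horizontal lines project to geodesics up to second order. As $\xi=-\frac14\grad\dot u$, a horizontal vector $v$ satisfies
$$
(\dot g+L_\xi g)(v,v)=-\re(\nabla\dot\eta)(v,v)=\re\eta(A(v,v)).
$$
The last equality follows by differentiating $\nabla^{1,0}\eta=-a\,\eta\otimes\eta$ in $\kappa$. By Proposition~\ref{P:inequality}, the right side has modulus at most $(c/a)g(v,v)$.

It is also bounded uniformly up to $a=0$. Indeed, in a chart $A$ is the sum of the tensors $A_i$ of the factors and a bounded tensor. Moreover $\eta\circ A_i=U_s\,h_i(A_i,e_i)$, which is bounded by Proposition~\ref{P:inequality} for that factor.
\end{proof}

We use this isotopy to regard all the $\Sph_\kappa$ as one space $\Sph$, with metrics $d_\kappa$. Since $\dot a=-c$, formula~\eqref{E:sphere} gives
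\begin{equation}\label{E:shrink}
\frac{a'}{a}\,d_\kappa\ \leq\ d_{\kappa'}\ \leq\ \min\Bigl(1,\;e^{C(\kappa'-\kappa)}\sqrt{a'/a}\Bigr)\,d_\kappa\qquad(\kappa\leq\kappa'<1/c).
\end{equation}
The next result contains Theorem~\ref{T:cover}, which is the case $\kappa=0$.

\begin{theorem}\label{T:dunkl}
The space $X_\kappa$ is CAT($0$) for every admissible $\kappa$.
\end{theorem}

\begin{proof}
We use induction on the rank, and may suppose that $W$ is irreducible. We must show that $\Sph_\kappa$ is CAT($1$). If $n=1$ it is a line. If $n\geq2$, then by induction it satisfies the link condition, and $Y$ is CAT($0$).

The regular part of $\Sph$ is a principal $\R$-bundle over that of $Y$, with connection $\vartheta$. We first note that
\begin{equation}\label{E:holonomy}
\mbox{the holonomy along a loop of length $L$ in $Y$ is at most $C(L+L^2)$.}
\end{equation}
Indeed, a short loop lies over a chart, where the bundle has a section on which $\vartheta$ is bounded. A longer loop can be cut into $O(L^2)$ short ones because $Y$ is CAT($0$), and these can be moved into the regular part.

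Suppose that some $\Sph_\kappa$ is not CAT($1$). By~\eqref{E:shrink} and Corollary~\ref{C:systole}, for all small $a$ there is an isometric circle of length $L\sqrt a$, with $L$ bounded. Divide lengths by $\sqrt a$, so that the metric becomes $g+a\vartheta^2$. Here $g$ is within a factor $1+O(a)$ of the metric of $Y$.

Take four equally spaced points on the circle. Approximate them, and the arcs between them, in the regular part. Map them to $Y\times\R$, using the integral of $\sqrt a\,\vartheta$ along the arcs as second coordinate. By~\eqref{E:holonomy}, replacing these arcs by other paths of length $O(L)$ changes the integral by $O(L\sqrt a)$. So the image quadrilateral has sides at most $(\frac14+o(1))L$. Lifting its diagonals shows that they are at least $(\frac12-o(1))L$. For small $a$ this contradicts the quadrilateral inequality.
\end{proof}

\section{Artin complexes are negatively curved}\label{S:complex}

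Let $G$ be spherical. The local fundamental group of $M/W$ at a face of type $T$ is $G_T$. So the preimage in $X_0$ of the real part of $V$ is the cone over $\Sigma(2)$. The maps $x+iy\mapsto x+ity$, for $0<t\leq1$, lift to equivariant $1$-Lipschitz maps of $\widetilde M$. As $t\to0$ they converge to a $1$-Lipschitz retraction onto that cone, which we denote by $\re$. Hence the cone is CAT($0$), and $\Sigma(2)$ is CAT($1$); compare~\cite{Allcock}. We now vary $\lambda$.

\begin{lemma}\label{L:simplex}
Let $S$ be irreducible and $\lambda>\rho_S$. For small $\eps>0$ there is a map $\Sigma(\lambda+\eps)\to\Sigma(\lambda)$ that preserves every closed simplex, moves points by $O(\eps)$, and has Lipschitz constant $1+O(\eps^2)$.
\end{lemma}

\begin{proof}
Let $\alpha_s$ be vectors with Gram matrix $\lambda I-N$, and let $\omega_s$ be the dual basis. Let $Q$ be the cone defined by $\langle\alpha_s,\cdot\rangle\geq0$. The vectors $\alpha'_s=\alpha_s+\frac\eps2\omega_s$ have Gram matrix $(\lambda+\eps)I-N+O(\eps^2)$. So, up to the permitted error, we may use the cone $Q'$ which they define.

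The nearest point projection $Q'\to Q$ sends $p$ to $p^*=p+\sum m_s\alpha_s$, where $m_s\geq0$ and $m_s\langle\alpha_s,p^*\rangle=0$. The entries of $(\lambda I-N)^{-1}$ are positive, so $\langle\omega_s,\cdot\rangle\geq0$ on $Q'$ for small $\eps$. Thus $\langle\alpha_s',p\rangle=0$ implies $\langle\alpha_s,p\rangle\leq0$. If $\langle\alpha_s,p^*\rangle$ were then positive, we would have $m_s=0$, and so $\langle\alpha_s,p^*\rangle\leq\langle\alpha_s,p\rangle\leq0$. Hence faces go to faces.

For a unit vector $p$ we have $|p-p^*|=O(\eps)$ and $|p^*|^2=1-|p-p^*|^2$. So $p\mapsto p^*/|p^*|$ has the required Lipschitz constant. Apply this map to every chamber.
\end{proof}

\begin{theorem}\label{T:links}
If $\lambda\geq2$ and $\lambda>\rho_S$, then $\Sigma_S(\lambda)$ is CAT($1$). If $S$ is irreducible and not spherical, then $\Sigma_S(\rho_S)$ is CAT($0$).
\end{theorem}

\begin{proof}
We use induction on $|S|$, and may suppose that $S$ is irreducible and $|S|\geq2$. The link condition holds by induction. If $G$ is not spherical, then $\Sigma$ is simply connected (it is a tree when $|S|=2$). This gives the second statement.

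Suppose that $\Sigma(\lambda)$ is not CAT($1$). By Lemma~\ref{L:simplex} and Corollary~\ref{C:systole}, it still contains an isometric circle of length less than $2\pi$ when $\lambda$ decreases within the stated range. In spherical type this fails at $\lambda=2$. Otherwise let $\lambda\downarrow\rho_S$. The simplices shrink, and after rescaling they converge to the Euclidean one. So $\Sigma(\lambda)$, rescaled, is $(1+o(1))$-bi-Lipschitz to a CAT($0$) space. This contradicts the quadrilateral inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:hyperbolic}]
Here $\rho_S>2$ and $|S|\geq3$. Choose a rational $\lambda<\rho_S$ that is larger than $2$ and than every $\rho_T$ with $T\neq S$. Then $\Sigma(\lambda)$ is piecewise hyperbolic and simply connected, and its links are CAT($1$) by Theorem~\ref{T:links}.
\end{proof}

For irreducible non-spherical $G$, we write $D$ for this CAT($-1$) complex if $\rho_S>2$, and for the CAT($0$) complex $\Sigma(2)$ if $G$ is affine.

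\section{Geodesics can be computed}\label{S:effective}

To recognize a geodesic of $D$ one must certify that two points of a link are at distance at least $\pi$. Since links are not locally finite, this requires a bound on the group elements which a shorter path could involve. We obtain it by running the above deformations backwards. Throughout, the Coxeter graph is fixed, and $f$ denotes a recursive function that may change from line to line.

A point of $\Sigma$, or of the cone over it, will be given together with a chamber containing it. The {\bf cost} of two points, in chambers $g$ and $h$, is $|g^{-1}h|$. In $X_\kappa$ we consider only regular points. Two of them have cost at most $r$ if they are joined by a path in $\widetilde M$ of Euclidean length at most $r$, which stays within $r$ of the origin and at least $1/r$ away from the mirrors. We define costs in $\Sph_\kappa$ and $Y$ in the same way, using the round sphere and the projective space. Costs are subadditive.

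Along such a path, the Dunkl and Euclidean metrics differ by a factor of at most $f(r)$, by Gronwall's lemma. So the isotopy of Proposition~\ref{P:flow} changes costs at most by a recursive function. So does $\re$, because such a path is homotopic to one that crosses at most $f(r)$ real walls.

\begin{definition}
One of these spaces is {\bf effective below $R$} if there is a recursive function $f$ with the following property. If $p,q$ have cost at most $r$ and $d(p,q)\leq R-1/r$, then every point of the geodesic $[p,q]$ is within $1/r$ of a point whose cost from $p$ is at most $f(r)$.
\end{definition}

For a family of spaces, we ask that one function $f$ work on each compact set of parameters.

\begin{lemma}\label{L:local}
Suppose that the links $\Sph_\kappa$ or $\Sigma_T(\lambda)$ which occur in the local structure of one of our spaces are effective below $\pi$. Then that space is effective below some $R>0$.
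\end{lemma}

\begin{proof}
Consider first a cone over such a link. If two points subtend an angle that is not too close to $\pi$, the geodesic between them lies over a geodesic of the link. Otherwise it is as close as we wish to the union of the two radial segments. So these cones, and their products, are effective at all distances.

By cocompactness, two nearby points lie well inside a lifted chart or a vertex star. It remains to bound their cost in the local model in terms of their global cost. For $\Sigma$ this follows from Theorem~\ref{T:retraction}. In the other cases, forget the mirrors that miss the centre $x$ of the chart, and shrink the given path towards $x$.
\end{proof}

A {\bf chain} is a sequence of points $p_j$. Its {\bf steps} are the pairs $p_j,p_{j+1}$, and its length is the sum of their distances. The next lemma is Birkhoff's shortening process.

\begin{lemma}\label{L:birkhoff}
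Let $Z$ be CAT($0$) or CAT($1$), and effective below $R$. Suppose that $p$ and $q$ are joined by a chain with at most $r$ steps, each of cost at most $r$ and of length at most $R/2$. In the CAT($1$) case suppose also that its length is at most $\pi-1/r$. Then every point of $[p,q]$ is within $1/r$ of a point whose cost from $p$ is at most $f(r)$.
\end{lemma}

\begin{proof}
Let $Z$ be CAT($0$). Subdivide the chain into $m$ very short steps. Replace all inner points simultaneously by the midpoints of their neighbours, and repeat. The longest step does not grow. Let $\eps_j$ be the distance from $p_j$ to the $j$-th of $m+1$ equally spaced points on $[p,q]$. Each round replaces $\eps_j$ by at most $(\eps_{j-1}+\eps_{j+1})/2$. So the $\eps_j$ tend to $0$ at a rate depending only on $m$, and $f(r)$ rounds suffice. Midpoints depend on the endpoints in a $1$-Lipschitz way. We may therefore use sufficiently good approximations of bounded cost in each round.

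If $Z$ is CAT($1$), work in the cone over $Z$. Developing the chain into a plane gives a path of length at most $2\cos(1/2r)$ between two points of radius $1$. Subdivide it evenly and finely. All later chains are essentially no longer than this, so they stay a definite distance away from the apex. Hence only small angles occur, and the same argument applies.
\end{proof}

\begin{proposition}\label{P:effective}
The spaces $\Sph_\kappa$, for admissible $\kappa$, and $\Sigma_S(\lambda)$, for $\lambda\geq2$ and $\lambda>\rho_S$, are effective below $\pi$.
\end{proposition}

\begin{proof}
We may suppose that $S$ is irreducible, and rank one is clear. By induction and Lemma~\ref{L:local}, all the spaces below are effective at small distances.

Let $p,q\in\Sph$ have cost at most $r$, with $d_\kappa(p,q)\leq\pi-1/r$. Their images in $Y$ are at distance at most a constant. Lemma~\ref{L:birkhoff}, applied in $Y$, joins the images by an arbitrarily fine chain of bounded length and of cost $f(r)$. Lift it to $\Sph$, starting at $p$, by lifting short paths horizontally. By~\eqref{E:holonomy} the lifted steps have cost $f(r)$, and the last point differs from $q$ by a bounded translation along the fibre. So $p$ and $q$ are joined by a fine chain of cost $f(r)$, whose $d_\kappa$-length is bounded independently of $r$. By~\eqref{E:shrink}, its $d_{\kappa'}$-length is less than $1$ for some fixed $\kappa'<1/c$.

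Apply Lemma~\ref{L:birkhoff} to $d_{\kappa'}$. Then decrease the parameter from $\kappa'$ to $\kappa$ in $f(r)$ small stages. At every stage the distance from $p$ to $q$ is at most $\pi-1/r$, by~\eqref{E:shrink}. So a nearly geodesic chain for one stage has length at most $\pi-1/(2r)$ for the next, and Lemma~\ref{L:birkhoff} applies again. This proves the statement for $\Sph_\kappa$.

The retraction $\re$ now gives the statement for $\Sigma(2)$ in spherical type. For the other $\Sigma(\lambda)$ we use the same continuation. Decrease $\lambda$ in small stages, and move $p$ and $q$ within their chambers by the maps of Lemma~\ref{L:simplex}. With $f(r)$ stages, their distance remains at most $\pi-1/(2r)$. In spherical type we stop at $\lambda=2$. Otherwise Lemma~\ref{L:birkhoff}, applied in $\Sigma(\rho_S)$, gives a chain of cost $f(r)$ and of bounded Euclidean length. This chain has length less than $1$ in $\Sigma(\lambda')$ for a fixed $\lambda'$ close to $\rho_S$, and we stop there. In both cases we then return to $\lambda$ as before.
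\end{proof}

We call a point of $\Sigma$ {\bf algebraic} if it has algebraic coordinates in $K$. Chambers are specified by words.

\begin{theorem}\label{T:compute}
\begin{enumerate}
\item If $G$ is irreducible and not spherical, one can compute the geodesic between two algebraic points of $D$.
\item The word problem in $G$ is solvable.
\item Let $\lambda\geq2$ be rational, with $\lambda>\rho_S$. For algebraic $p,q\in\Sigma(\lambda)$ one can compute $\min(d(p,q),\pi)$ to any precision, and decide whether $d(p,q)\geq\pi$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $|S|$. A geodesic of $D$ minimizes length among the broken lines through a fixed sequence of simplices. The length, or its exponential in the hyperbolic case, is semialgebraic. So the break points may be taken to be algebraic. Enumerate all broken lines with algebraic break points, together with proofs of the equalities between words which they require. By (3) for the links, we can recognize the local geodesics among them, and these are geodesics. This proves (1).

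Applying (1) to the centres of two chambers solves the word problem. Spherical groups are covered by Garside theory, and reducible groups are direct products. This proves (2).

By (2) and (3) for the links, we can compute distances between nearby points, using the cone formula in a vertex star. By Proposition~\ref{P:effective}, we can then approximate $\min(d(p,q),\pi)$ by examining finitely many fine chains of bounded cost with rational coordinates.

Finally, $d(p,q)<\pi$ if and only if the corresponding unit vectors of the cone are at distance less than $2$. In that case the geodesic between them crosses boundedly many simplices. Its length is the least length of a broken line through faces of the same types, and this does not depend on the group elements involved. So the length belongs to a finite set of algebraic numbers, which can be computed from the coordinates of $p$ and $q$. A good enough approximation therefore decides whether it is less than $2$.
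\end{proof}

The same enumeration finds either an invariant cell or an axis in $D$ for any element of $G$, possibly composed with a graph automorphism.

\section{Conjugacy is decidable}\label{S:conjugacy}

The induction requires a slightly stronger statement. Let $\Omega$ be a group of automorphisms of the Coxeter graph. It may be arbitrary if $G$ is spherical. If $G$ is affine, we take $\Omega$ so that $\widehat W=W\rtimes\Omega$ is the extended affine Weyl group. In all other cases $\Omega$ is trivial. The group $\widehat G=G\rtimes\Omega$ acts on $\Sigma$, and we put $|g\omega|=|g|$.

\begin{theorem}\label{T:induction}
One can decide whether two elements of $\widehat G$ are conjugate by an element of $G$.
\end{theorem}

This implies Theorem~\ref{T:main}, since a conjugating element that is known to exist can be found by enumeration. We prove it by induction on $|S|$.

The spherical case follows from the standard argument for biautomatic groups~\cite{GS}. If $x_0\,\omega(g)=g\,y_0$, then the normal forms of $g$ and $\omega(g)$, starting at $1$ and $x_0$, stay within distance $C(1+|x_0|+|y_0|)$ of each other. If the same difference occurs twice, we can shorten $g$. So $|g|$ may be bounded recursively. The remaining reducible groups are direct products, and are handled one factor at a time.

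\subsection{Conjugating by a parabolic subgroup}

For cells $c=hG_T$ and $c'=kG_T$, we write $\Tr(c,c')=kG_Th^{-1}$ for the set of elements of $G$ that send $c$ to $c'$. The next proof follows geodesics, as is done for intersections of parabolic subgroups in~\cite{CMV}.

\begin{lemma}\label{L:transporter}
One can decide whether $\Tr(c,c')\cap\Tr(e,e')$ is empty. If it is not, it equals $\Tr(b,b')$ for some cells $b\subset c$ and $b'\subset c'$, which can be computed.
\end{lemma}

\begin{proof}
Suppose that $G$ is spherical. After translation, the set is $G_T\cap uG_Uv^{-1}$. If $pv=uq$ with $p\in G_T$ and $q\in G_U$, the above argument shortens $p$ and $q$ within these subgroups. So we can decide whether there is a solution. The same argument shows that $G_T\cap vG_Uv^{-1}$ is generated by its elements of recursively bounded length. This group has the form $hG_{U'}h^{-1}$, and we can find $h$ and $U'$ by enumeration.

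For other groups we use induction. We may suppose that $G$ is irreducible and that the four cells are simplices of $D$. Compute the geodesics from the centre of $c$ to that of $e$, and from the centre of $c'$ to that of $e'$. Let $c=c_0,\ldots,c_m=e$ and $c'=c'_0,\ldots,c_{m'}'=e'$ be the open simplices that they meet. An element of the intersection sends one geodesic to the other. So the intersection is empty unless the two sequences have the same types, and then it equals $\bigcap\Tr(c_j,c_j')$.

Consecutive cells are nested. Suppose that $\bigcap_{i>j}\Tr(c_i,c_i')=\Tr(b,b')$, with $b\subset c_{j+1}$ and $b'\subset c'_{j+1}$. If $c_{j+1}\subset c_j$, the condition for $j$ adds nothing. Otherwise $b$ and $c_j$ both lie in $c_{j+1}$, and we apply the lemma in the corresponding proper parabolic subgroup. Continue until $j=0$.
\end{proof}

\begin{proposition}\label{P:parabolic}
Given $x,y\in\widehat G$ and $T\neq S$, one can decide whether $p^{-1}xp=y$ for some $p\in G_T$.
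\end{proposition}

\begin{proof}
We may suppose that $x=x_0\omega$ and $y=y_0\omega$. Every solution lies in $G_T\cap x_0G_{\omega(T)}y_0^{-1}$. If this set is not empty, Lemma~\ref{L:transporter} writes it as $kG_Uh^{-1}$, with $k,h\in G_T$ and $U\subset T$. If $U\neq T$, replace $x,y,T$ by $k^{-1}xk$, $h^{-1}yh$, $U$ and start again.

Let $U=T$. Then $G_T\subset xG_Tx^{-1}$ and $x^{-1}y\in G_T$. The parabolic subgroups $W_T\subset\bar x_0W_{\omega(T)}\bar x_0^{-1}$ have the same rank, so they are equal. Hence the shortest element $v$ of $W_T\bar x_0$ conjugates $\omega(T)$ to $T$. Let $\omega'$ be the graph automorphism $t\mapsto v\,\omega(t)v^{-1}$ of $T$, and put $k=\pi_T(x_0)$. For $p=xqx^{-1}\in G_T$, Theorem~\ref{T:retraction} gives
$$
pk=\pi_T(px_0)=\pi_T(x_0\,\omega(q))=k\,\omega'(q).
$$
So $x$ acts on $G_T$ in the same way as $k\omega'$. Our equation becomes $p^{-1}(k\omega')p=k\omega'\cdot x^{-1}y$ in $G_T\rtimes\langle\omega'\rangle$. The automorphism $\omega'$ is trivial on the non-spherical components of $T$, by Deodhar's theorem (there are no such components if $\Omega\neq1$). So the induction hypothesis decides this equation.
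\end{proof}

We say that $x$ and $y$ differ by a {\bf parabolic move} if they are conjugate by an element of some $G_T$ with $T\neq S$.

\subsection{Fixed points and unique axes}

Let $G$ be irreducible and not spherical, and let $x,y\in\widehat G$. Compute an invariant cell or an axis for each of them. If the outcomes are of different kinds, then $x$ and $y$ are not conjugate.

Suppose that both have fixed points. After conjugation, they preserve cells $G_T$ and $G_U$. If $x=gyg^{-1}$, then $x$ preserves $G_T$ and $gG_U$. Its fixed set is connected, so these cells are joined by a sequence of $x$-invariant cells $c_j$ in which consecutive cells are nested. Put $g_j=\pi_{c_j}(1)$. Projections are equivariant and $1$-Lipschitz, so $|g_j^{-1}xg_j|\leq|x|$. Consecutive elements $g_j^{-1}xg_j$ differ by a parabolic move. The first of them is $x$, and the last differs from $y$ by a parabolic move. So $x$ and $y$ are conjugate if and only if they are connected by parabolic moves within the finite set of elements of length at most $\max(|x|,|y|)$. This is decidable.

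Suppose that both have axes, and that $D$ is CAT($-1$) or a tree. Then axes are unique. Choose a cell $hG_T$ that meets the axis of $y$. A conjugating element, multiplied by a power of $x$, sends it to one of the finitely many cells $kG_T$ along one period of the axis of $x$. So it suffices to apply Proposition~\ref{P:parabolic} to the pairs $k^{-1}xk$, $h^{-1}yh$.

It remains to treat elements with an axis in an affine group with $|S|=n+1\geq3$.

\subsection{Tubes}

Let $W$ be the affine Weyl group of an irreducible root system $\Phi$ of rank $n\geq2$. Let $M\subset V$ be the complement of the complex mirrors $\alpha=k$, for $\alpha\in\Phi$ and $k\in\Z$. Let $X$ be the completion of $\widetilde M$. The lifts of $W$ and $\widehat W$ to $\widetilde M$ form the groups $G$ and $\widehat G$~\cite{vdL}. As in Section~\ref{S:complex}, the real part of $X$ is $D$, and there is an equivariant retraction $\re:X\to D$. We write $\im p$ for the imaginary part of the image of $p$ in $V$. Costs in $X$ are defined as before, but with no condition on the distance to the origin.

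For a real vector $v\neq0$, put
$$
U_v=\{z\in M\;:\;\alpha(\im z)>0\mbox{ for all roots with }\alpha(v)>0\}.
$$
A {\bf tube} is a component $\mathcal T$ of the preimage of some $U_v$ in $\widetilde M$. We also regard it as an open subset of $X$. A chamber is {\bf adjacent} to $\mathcal T$ if the ray from its centre in the direction $iv$ enters $\mathcal T$. Each chamber is adjacent to finitely many tubes.

We say that $x$ and $y$ differ by a {\bf tube move} if $x$ preserves a tube adjacent to two chambers $1$ and $g$, and $y=g^{-1}xg$.

\begin{lemma}\label{L:tubes}
For every tube $\mathcal T$ there is a $1$-Lipschitz retraction $\pi_{\mathcal T}$ of $G$ onto the set of chambers adjacent to $\mathcal T$, which commutes with the stabilizer of $\mathcal T$. One can decide whether two elements differ by a tube move.
\end{lemma}

\begin{proof}
Let $M_v\supset M$ be the complement of the mirrors with $\alpha(v)=0$. Translation along $iv$ shows that $U_v\to M_v$ is a homotopy equivalence. So the induced map $\widetilde M\to\widetilde M_v$ identifies $\mathcal T$ with the whole preimage of $U_v$. Given a chamber, there is exactly one chamber adjacent to $\mathcal T$ whose centre has the same image in $\widetilde M_v$. This defines $\pi_{\mathcal T}$.

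Neighbouring chambers are joined by a half turn around a single mirror. Translating its image along $iv$ gives a half turn around the same mirror, possibly on the other side. So $\pi_{\mathcal T}$ is $1$-Lipschitz.

Let $L$ be the stabilizer of $\mathcal T$ in $\widehat G$. It is the group of all lifts to $\widetilde M_v$ of the elements of $\widehat W$ whose linear part fixes $v$. The chambers adjacent to $\mathcal T$ therefore form a set $(L\cap G)F$ with $F$ finite. The retraction shows that $L$ is finitely generated and undistorted, so membership in $L$ is decidable.

The space $M_v$ is the product of some $\C^k$ and of the mirror complements of affine groups $G_i$ of smaller rank. Accordingly $L$ embeds in $\Z^k\times\prod\widehat G_i$. The image of $L\cap G$ in $\prod\widehat G_i$ is a finite union of cosets of $\prod G_i$. By induction we can decide whether two elements of $L$ are conjugate under $L\cap G$. Apply this to $x$ and $hyh^{-1}$, for each tube adjacent to $1$ and each $h\in F$.
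\end{proof}

\subsection{A complex hyperbolic deformation}

We want a metric which is negatively curved near $D$, and in which paths become shorter as they move up a tube. We begin with its local model.

\begin{lemma}\label{L:ball}
Let $Z$ be a product of $\C^d$ and of cones $X_\kappa$. Give a small ball around its apex the completed metric with K\"ahler potential $-\log(1-|w|^2)$. Then this ball is CAT($-1$). The geodesic from $w$ to $w'$ consists of the points $t^{-1}z$, where $(t,z)$ runs along the segment in $\C\times Z$ from $(1,w)$ to $e^{i\theta}(1,w')$, for some small $\theta$.
\end{lemma}

\begin{proof}
Scalars close to the positive reals act on $Z$ through flat coordinates. Put $\langle z,z'\rangle=|z||z'|\cos\angle(z,z')$. This is concave in each variable, because $Z$ is CAT($0$). Hence
$$
B\bigl((t,z),(t',z')\bigr)=\re(t\bar t')-\langle z,z'\rangle
$$
is convex and homogeneous in each variable. Represent $w$ by points $p=(t,z)$ with $w=t^{-1}z$, $B(p,p)=1$ and $\arg t$ small. Define
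$$
\cosh d(p,q)=\max_{|\theta|\leq1}B(e^{i\theta}p,q).
$$
Since the ball is small, the maximum is attained near $\theta=0$, and does not depend on the representatives. It is at least $1$, with equality only for equal points of the ball. As a maximum of convex functions, it is convex in $q$.

Choose $q$ so that $B(p,q)=\cosh L$, where $L=d(p,q)$. The points $p$ and $q$ span a flat sector. In it, put $q_s=(\sinh(L-s)\,p+\sinh(s)\,q)/\sinh L$. Then $B(q_s,q_s)=1$, and convexity gives
$$
\cosh d(o,q_s)\leq\frac{\sinh(L-s)\cosh d(o,p)+\sinh(s)\cosh d(o,q)}{\sinh L}
$$
for every $o$. The left side is at least $1$, which forces $L\leq d(o,p)+d(o,q)$. Applying the inequality with $o=q$, and then on a subsegment with $o=q_s$, shows that $s\mapsto q_s$ is a geodesic. The displayed formula is then the CAT($-1$) inequality.

Near any point $w_0$, the cone $Z$ is the product of some $\C^{d'}$ containing $w_0$ and a smaller cone. In this splitting $d(w_0,w)$ is given, for $w$ near $w_0$, by the usual formula for complex hyperbolic distance. It therefore equals the Riemannian distance from $w_0$. Two length metrics that agree in this sense at every point are equal.
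\end{proof}

\begin{proposition}\label{P:deformation}
There are $\widehat W$-invariant metrics $g_\kappa$ on $M$, each defined on a region that exhausts $M$ as $\kappa\downarrow0$, and constants $c_0,K_0>0$, with the following properties. For every $K$ there is $C_K$ such that, for $0<\kappa\leq1/C_K$ and over $\{|\im z|\leq K\}$:
\begin{enumerate}
\item An equivariant isotopy, independent of $K$ and moving points by less than $1$, makes $g_\kappa$ $(1+C_K\kappa)$-bi-Lipschitz to the Euclidean metric. We write $d_\kappa$ for the resulting metric on part of $X$.
\item The $d_\kappa$-balls of radius $1/C_K$ are complete and CAT($-\eps$), where $\eps=1/\cos(\pi\kappa/2)-1$. The metric $d_\kappa$ is effective below $1/C_K$, uniformly in $\kappa$.
\item Let $v$ be a unit vector on an edge of a Weyl chamber. Wherever $\alpha(\im z)\geq K_0$ for all roots with $\alpha(v)>0$, translation along $iv$ contracts $g_\kappa$-lengths at a rate of at least $c_0\kappa$.
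\end{enumerate}
\end{proposition}

\begin{proof}
We use the toric Dunkl connection of~\cite{Looijenga,Shen}. Let $\pi_\alpha$ be the projection onto the line of $\alpha$, and put
$$
A(v,w)=\sum_{\alpha>0}\pi\cot(\pi\alpha(z))\,\alpha(v)\,\pi_\alpha w,\qquad\nabla^\kappa=d-\kappa A .
$$
The curvature of $\nabla^\kappa$ is $\kappa^2[A(u,\cdot),A(v,\cdot)]$. By reflection symmetry this commutator has no pole along a mirror. It is periodic, and bounded away from the mirrors, so it is constant. The second exterior power of the reflection representation is irreducible. So the commutator equals $w\mapsto-\mu(\langle v,w\rangle u-\langle u,w\rangle v)$ for a real constant $\mu$, where $\langle\,,\rangle$ is now the Euclidean bilinear form. Hence
$$
\mathcal D_u(v,s)=\bigl(\nabla^\kappa_uv+su,\ u(s)+\mu\kappa^2\langle u,v\rangle\bigr)
$$
is an invariant flat connection on $TM\oplus\C$. The section $F=(0,1)$ develops $M$ locally biholomorphically into $\mathbb P^n$.

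Let $z_0\in V$. By Takano's theorem, $\mathcal D$ is isomorphic near $z_0$ to the sum of a trivial connection and the Dunkl connection of $W_{z_0}$. Divide $F$ by its component in the trivial summand. This gives flat affine coordinates, whose connection differs from $\nabla^\kappa$ by a holomorphic tensor. So Lemma~\ref{L:chart} provides charts $\Psi_\kappa$, with $\Psi_0$ a translation.

As in Section~\ref{SS:dunkl}, the walls of the fundamental alcove give parallel sections $n_s$ and $\phi_s$ satisfying~\eqref{E:gram}. If the Coxeter graph is a cycle, the rescaling is possible because a symmetry of the alcove reverses the cycle. For small $\kappa$ the $\phi_s$ form a basis, since at $\kappa=0$ they are the simple affine roots. The matrix~\eqref{E:gram} has one negative eigenvalue, namely $-\eps$. It defines a parallel Hermitian form on the dual bundle. Let $h$ be the dual form, which has signature $(n,1)$.

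In a chart, $h$ splits as in~\eqref{E:split}, and the eigenvalue that tends to $0$ belongs to the block with trivial monodromy. Therefore
$$
-\eps\,h(F,F)=|l|^2\,(1-\eps|w|^2).
$$
Here $l$ is the value on $F$ of a parallel covector, and it is constant at $\kappa=0$. The point $w$ lies in the model cone, and is obtained from the chart by a projective change of $\tau$ and a scalar factor. All these data are analytic in $\kappa$. We define $g_\kappa$ by the invariant potential $-\eps^{-1}\log(-h(F,F))$. Locally it has potential $-\eps^{-1}\log(1-\eps|w|^2)$. After a constant normalization, which we ignore, $g_0$ is Euclidean.

To prove (1), first work in one chart. On each factor $V_i$ use the field $\xi_i-(\partial_\kappa\log r_i)\,e_i$. It is moderate, and its flow keeps $r_i$ and $\vartheta_i$ fixed. By Proposition~\ref{P:flow}, the pullback of $h_i$ has bounded derivative in $\kappa$. The metric $g_\kappa$ is built from $d\tau$, $h_i$ and $\partial r_i^2$, with coefficients that are analytic in $\kappa$, $\tau$ and $r_i^2$. Taking into account the velocity of the chart, we obtain a moderate local field $\zeta$ for which $\dot g+L_\zeta g$ is bounded. Patch these fields with an invariant partition of unity $\chi_j$, and average over $\Omega$. The new terms $d\chi_j\cdot g(\zeta_j,\cdot)$ are bounded. The resulting flow is the required isotopy.

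Statement (2) follows from Lemma~\ref{L:ball}. Effectivity follows from its description of geodesics, together with Proposition~\ref{P:effective} and the proof of Lemma~\ref{L:local}.

For (3), note that the Levi-Civita connection of $g_\kappa$ is $\nabla^\kappa-\omega\otimes\Id-\Id\otimes\,\omega$, where $\omega=\partial\log(-h(F,F))$. We have $\nabla^\kappa dl=O(\kappa^2)$, so the term of order $\kappa$ in $\log|l|^2$ is an affine function. As $\eps=O(\kappa^2)$, this is also the term of order $\kappa$ in $\log(-\eps h(F,F))$. It is therefore $W$-invariant, hence constant. So $\omega=O(\kappa^2)$.

On the other hand, $\cot(\pi\alpha)\to-i$ as $\im\alpha\to+\infty$. In the region described in (3) we thus have
$$
\nabla^\kappa(iv)=-\kappa\,(P+P'),\qquad P=\pi\sum_{\alpha(v)>0}\alpha(v)\,\pi_\alpha ,
$$
where $P'$ is holomorphic, invariant under the local reflection groups, and as small as we wish if $K_0$ is large. The operator $P$ is positive definite, because the roots in the sum span $V$. It commutes with the local reflection groups, so it preserves $V_0$ and is scalar on each $V_i$. Hence it is uniformly positive in the model metric, and Lemma~\ref{L:estimates} bounds $P'$. The chart differs from a translation, and $g_\kappa$ from the model metric, by $O(\kappa)$. So $L_{iv}g_\kappa\leq-2c_0\kappa\,g_\kappa$ for small $\kappa$, with $c_0$ independent of $K$.
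\end{proof}

\subsection{The affine case}

Let $x,y\in\widehat G$ have axes in $D$, which we have computed. We may suppose that they have the same translation length $\ell>0$.

We first fix some constants. Choose $H$ so large that every ball of radius $5$, centred at a real vector of norm at least $H$, satisfies the inequalities in Proposition~\ref{P:deformation}(3) for some $v$. Put
$$
C=2C_{H+3},\qquad R=36\,C/c_0,\qquad K=H+20R+20 .
$$
From $\ell$ we can compute a rational $\kappa>0$ so small that Proposition~\ref{P:deformation} applies with $K$, and that $(C+C_K)\kappa(1+\ell^2)$ is very small. Then choose $m$ so that $\ell/m$ is much smaller than $1/C_K$, and than a Lebesgue number of the cover of $D$ by open vertex stars.

Let $\mathcal P$ be the space of chains $P=(p_j)_{j\in\Z}$ over $\{|\im z|\leq K\}$ that satisfy
$$
p_{j+m}=xp_j,\qquad d_\kappa(p_j,p_{j+1})\leq(1+C\kappa)\ell/m .
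$$
We write $|P|$ for the length of one period, and call $|\im p_0|$ the {\bf height} of $P$. Equally spaced points on an axis of $x$ in $D$ form such a chain, with room to spare. These chains form a connected set, because the union of the axes is convex.

Join consecutive points of a chain by geodesics. One period has Euclidean length at most $(1+O(\kappa))\ell$, and its real part has length at least $\ell$. So its imaginary part varies by less than $1$. This has two consequences.
\begin{enumerate}
\item[(a)] A chain of height at most $H$ has $|P|\geq(1-C\kappa)\ell$.
\item[(b)] A chain of height at least $H$ lies in an $x$-invariant tube, in the region where Proposition~\ref{P:deformation}(3) applies.
\end{enumerate}
For (b), note that $p_0$ and $xp_0$ lie over the same $U_v$, so the linear part of $x$ fixes $v$.

The {\bf size} of a path in $\mathcal P$ is the greatest length of its coordinate paths. A path is {\bf straight} if its coordinates are local geodesics of constant speed. Along a straight path the lengths of the steps are convex functions. So the proof of the Cartan--Hadamard theorem~\cite[II.4]{BH} deforms any path, within $\mathcal P$, to a straight path with the same ends and no greater size. This works as long as the deformation stays well below height $K$, which will always be the case.

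A chain is {\bf $\beta$-balanced} if each $p_j$ is within $\beta$ of the midpoint of its neighbours.

\begin{lemma}\label{L:balanced}
One can compute $\beta>0$ with the following property. Let $P,P'\in\mathcal P$ be joined by a straight path, and let $P$ be $\beta$-balanced. Then $|P|\leq|P'|+C\kappa\ell$. If $P'$ is also $\beta$-balanced, then $\re p_0$ and some $\re p'_j$ lie in a common open vertex star.
\end{lemma}

\begin{proof}
Let $\gamma_j$ be the coordinate paths, and put $\varrho=1/(10C_K)$. Let $\mathcal N_j$ be the abstract closed $\varrho$-neighbourhood of $\gamma_j$. It consists of the pairs $(t,z)$ with $d_\kappa(\gamma_j(t),z)\leq\varrho$, where $(t,z)$ and $(t',z)$ are identified if this inequality holds on all of $[t,t']$. It is complete, contractible and locally CAT($-\eps$), hence CAT($-\eps$).

The $\varrho/2$-neighbourhood of $\gamma_j$ is convex in both $\mathcal N_j$ and $\mathcal N_{j+1}$. Glue along these subsets and take the completion. We obtain a CAT($-\eps$) space with an action of $x$ and an equivariant $1$-Lipschitz map to $(X,d_\kappa)$. In it, $x$ has positive translation length, and so has an axis. Both chains lift, with the same steps and midpoints.

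If $\beta$ is small, the steps of $P$ are nearly equal, so $d(p_{j-1},p_{j+1})\geq\ell/m$. Let $p_j$ be a point of $P$ at the greatest distance $t$ from the axis. The function $\phi=\sinh(\sqrt\eps\,d(\cdot,\mbox{axis}))$ satisfies $\phi''\geq\eps\phi$ along geodesics. Evaluating it at the midpoint of $p_{j-1}p_{j+1}$ gives
$$
\sinh\bigl(\sqrt\eps\,(t-\beta)\bigr)\cosh\bigl(\sqrt\eps\,\ell/2m\bigr)\leq\sinh(\sqrt\eps\,t).
$$
So $t\to0$ at a computable rate as $\beta\to0$. For small $\beta$ the chain $P$ therefore runs monotonically along the axis, and $|P|$ exceeds the translation length by at most $2mt$. This gives the first statement. If $P'$ is balanced too, then $p_0$ is within two step lengths of some $p_j'$, which gives the second.
\end{proof}

Fix this $\beta$. Let $\mathcal P_0$ be the set of chains that can be reached from the axes by rectifiable paths of chains of height at most $H$.

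\begin{lemma}\label{L:escape}
Suppose that $\mathcal P_0$ contains a chain of height $H$. Then it contains no $\beta$-balanced chain. Moreover, any two of its chains of height $H$ are joined by a path of chains, each of which lies in an $x$-invariant tube.
\end{lemma}

\begin{proof}
Call a chain $Q$ {\it short} if $|Q|\leq(1-7C\kappa)\ell$. By (b), we can raise a chain of height $H$ by translating it along $iv$ through the distance $R/4=9C/c_0$. This is a path of size at most $R/2$ inside a tube, and it ends at a short chain. On a straight path that ends at a short chain, convexity and (a) show that all chains after the first quarter have height greater than $H$.

Let $P_0\in\mathcal P_0$ have height $H$. We claim that every $P\in\mathcal P_0$ is joined, by a path of size at most $R$, to a short chain $Q$ which is connected to $P_0$ through tubes. This holds for $P_0$. Suppose that it holds for $P$, and that $P'\in\mathcal P_0$ is joined to $P$ by a path of size at most $R$. There is then a straight path from $P'$ to $Q$ of size at most $2R$. Its last chain of height $H$ lies in its first quarter, and the rest of the path lies in tubes. Raising that chain gives the required short chain for $P'$, at the end of a path of size at most $R/2+R/2$. This proves the claim.

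By (a) and Lemma~\ref{L:balanced}, no chain of $\mathcal P_0$ is balanced. Finally, suppose that $P$ has height $H$. Raise it to a short chain, and join this chain to $Q$ by a straight path. The path consists of short chains, so it lies in tubes by (a) and (b).
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{T:induction}]
Start with a chain on the computed axis of $x$, and move it slightly into the regular part. If some $p_j$ is more than $\beta$ away from the midpoint of its neighbours, move it to a very good approximation of that midpoint, and move its translates under $x$ accordingly. Repeat this until the chain is balanced, or until a move reaches height $H$.

Each move lowers the sum of the squares of the steps by at least $\beta^2$. So the number of moves has a computable bound. Exact midpoints do not increase the longest step, so with small enough errors the process stays in $\mathcal P_0$. By Proposition~\ref{P:deformation}(2), we can choose the approximations so that all costs have a computable bound. The same applies to $y$.

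We do not need to carry out these two processes. We only use them to compute a number $B$ such that, in both, the real parts of the points $p_0,\ldots,p_m$ of every chain lie in chambers of length at most $B$.

Suppose that $x=wyw^{-1}$ with $w\in G$. Then $w$ carries the process for $y$ into $\mathcal P_0$. There are two cases.

Suppose that $\mathcal P_0$ has no chain of height $H$. Then both processes end at balanced chains. A path between them can be straightened, since the deformation cannot leave $\mathcal P_0$. Apply Lemma~\ref{L:balanced}, and multiply $w$ by a power of $x$. We find $g,h\in G$ of length at most $B$ such that the chambers $g$ and $wh$ share a vertex. So $g^{-1}xg$ and $h^{-1}yh$ differ by a parabolic move.

Otherwise, by Lemma~\ref{L:escape}, both processes reach height $H$. There are then $g,h$ of length at most $B$ such that $g$ and $wh$ are adjacent to $x$-invariant tubes, and these tubes are joined by a path of chains lying in invariant tubes. If $U_v$ and $U_{v'}$ meet, their intersection is $U_{v+v'}$. So two invariant tubes that contain the same chain contain a common invariant tube. By compactness, our two tubes are joined by a finite sequence of invariant tubes $\mathcal T_j$ in which consecutive tubes are nested.

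Put $g_j=\pi_{\mathcal T_j}(g)$. By Lemma~\ref{L:tubes} we have $|g_j^{-1}xg_j|\leq|g^{-1}xg|$. Both $g_j$ and $g_{j+1}$ are adjacent to the larger of $\mathcal T_j$ and $\mathcal T_{j+1}$. So consecutive elements $g_j^{-1}xg_j$ differ by a tube move. The first of them is $g^{-1}xg$, and the last differs from $h^{-1}yh$ by a tube move.

We have shown that $x$ and $y$ are conjugate by an element of $G$ if and only if there are $g,h$ of length at most $B$ such that $g^{-1}xg$ and $h^{-1}yh$ are connected by parabolic moves and tube moves, within the finite set of elements of length at most $2B+\max(|x|,|y|)$. This is decidable by Proposition~\ref{P:parabolic} and Lemma~\ref{L:tubes}. The proofs of Theorems~\ref{T:induction} and~\ref{T:main} are complete.
\end{proof}

\end{document}
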